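# The reflection principle with a free edge: $C^1$ data and degenerate Levi transversality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sukhov proved that a $C^2$ holomorphic wedge, attached Levi transversally to a real-analytic generic manifold, has a real-analytic edge and continues across it. We prove this for $C^1$ data, as he conjectured, for transversality of any order, and for arbitrary real-analytic target sets. For smooth data, transversality may even fail at the point, provided it fails only to finite order. As a consequence, smooth CR diffeomorphisms of minimal, holomorphically nondegenerate, real-analytic generic manifolds are analytic in every codimension. We also prove that smooth CR maps from a minimal real-analytic generic manifold into a real-analytic strictly pseudoconvex hypersurface are analytic at every point.

## 1. Results

### Setting

Everything is local at $0$. Let $E\subset\mathbb C^p$ be a generic $C^1$ submanifold of codimension $d\ge1$ and CR dimension $n=p-d$. A *wedge with edge $E$* is an open set $W$ containing $x+\nu$ for all small $x\in E$ and all small $\nu$ in some nonempty open cone.

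We write $f\in A^k(W)$ if $f$ is holomorphic in $W$ and its derivatives of order $\le k$ extend continuously to $W\cup E$. For $k\ge1$, the restriction $f|_E$ is $C^1$ with differential $\sum f_{x_j}dx_j$, as one sees from the translates $f(x+\varepsilon\nu)$. A function is *flat* if it is $O(|x|^j)$ for every $j$.

Let $f(0)=0$ and $F(x)=(x,f(x))\in\mathbb C^N$. Suppose that $F(E)\subset M$, where $M$ is a real-analytic set. We ask when $E$ must be real-analytic and $f$ must extend holomorphically to a neighbourhood of $0$.

### Previous results

**Free edge.** Sukhov [S, Theorem 1] obtained both conclusions when $E$ is $C^2$, $f\in A^2(W)$, and the following *Levi transversality* condition holds. The set $M$ is a generic manifold with defining functions $r_1,\dots,r_d,\rho_1,\dots,\rho_\ell$ such that
$$
d(r_i\circ F)(0)\ \text{are independent},\qquad d(\rho_j\circ F)(0)=0,\qquad V+\sum_j\mathcal L_jV=T_0^cM. \tag{1}
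$$
Here $V=dF_0(T_0^cE)$, and $\mathcal L_j$ is the Hermitian operator on $T_0^cM$ representing the Levi form of $\rho_j$.

Sukhov conjectured that $C^1$ suffices. He records this for $d=1$, for products of analytic manifolds, and in the totally real case. I know of no later improvement of his theorem in which the edge is not assumed analytic.

**Analytic edge.** More is known when $E$ is real-analytic and $M=E\times M'$.

- Lamel [L] proved extension for $k$-nondegenerate $C^k$ maps that extend to a wedge.
- Coupet–Pinchuk–Sukhov [CPS] and Damour [D] treated smooth maps with zero-dimensional characteristic variety when $E$ is minimal. See also [MMZ1], and [MMZ2] for algebraic targets.
- Smooth CR diffeomorphisms that extend to a wedge are analytic if $M'$ is essentially finite [BJT]. Merker [Me] weakened this to holomorphic nondegeneracy for minimal *hypersurfaces*.
- Smooth CR maps between real-analytic strictly pseudoconvex hypersurfaces are analytic on a dense open set (Forstnerič [F]). Analyticity at every point is a long-standing conjecture, stated in [PS]. It was known for target dimension at most $2p$ [PS], and for spheres and algebraic targets [Mi, MMZ2].

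### New results

Let $\mathcal J_0$ be the space of functions $u(x,\zeta)=\rho(F(x),\zeta)$, where $\rho$ is holomorphic near $0\in\mathbb C^{2N}$ and $\rho(Z,\bar Z)=0$ on $M$. Let $\mathcal J_{j+1}$ be the linear span of $\mathcal J_j$ and all Jacobians
$$
\det\frac{\partial(u_0,\dots,u_d)}{\partial(x_{i_0},\dots,x_{i_d})},\qquad u_0,\dots,u_d\in\mathcal J_j .
$$
Each element of $\mathcal J_k$ is a holomorphic function of $x$, $\zeta$ and the jet $j^kf(x)$. A *Levi determinant of order $k$* is a function on $E$ of the form
$$
\det\frac{\partial(u_1,\dots,u_{N-n})}{\partial(\zeta_{i_1},\dots,\zeta_{i_{N-n}})}\bigl(x,\overline{F(x)}\bigr),\qquad u_1,\dots,u_{N-n}\in\mathcal J_k .
$$

**Theorem A.** *Let $M$ be any real-analytic set containing $F(E)$. Assume one of the following.*

*(a) $E$ is $C^1$, $f\in A^k(W)$ with $k\ge1$, and some Levi determinant of order $k$ is nonzero at $0$.*

*(b) $E$ is $C^\infty$, $f\in A^\infty(W)$, and some Levi determinant, of any order, is not flat at $0$.*

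*Then $E$ is real-analytic near $0$, and $f$ extends holomorphically to a neighbourhood of $0$.*

No minimality is assumed. Section 7 shows that (b) fails for every finite degree of smoothness, and also fails for flat determinants.

**Corollary 1.** *Sukhov's theorem holds when $E$ is $C^1$ and $f\in A^1(W)$.*

In the next two corollaries $E$ is real-analytic, $f\in A^\infty(W)$, and $L_1,\dots,L_n$ is a basis of the $(1,0)$ vector fields tangent to $E$.

**Corollary 2.** *Let $f(E)$ lie in a real-analytic set $M'=\{\rho'_j(Z',\bar Z')=0\}\subset\mathbb C^{N'}$. If some $N'\times N'$ determinant with rows of the form $L^\alpha[\partial_{\bar Z'}\rho'_j(f,\bar f)]$ is not flat at $0$, then $f$ extends holomorphically.*

Lamel's condition is that such a determinant be nonzero at $0$.

**Corollary 3.** *Let $f(E)\subset M'$, where $M'\subset\mathbb C^p$ is a holomorphically nondegenerate real-analytic generic manifold with $\dim M'=\dim E$. If $\det f'$ is not flat on $E$ at $0$, then $f$ extends holomorphically. In particular, if $E$ is minimal at $0$, every $C^\infty$ CR diffeomorphism $(E,0)\to(M',0)$ is real-analytic.*

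This contains the theorems of [BJT] and [Me] quoted above. For strictly pseudoconvex targets, no condition on the map is needed beyond smoothness.

**Theorem B.** *Let $E$ be a real-analytic generic manifold, minimal at $0$. Let $M'\subset\mathbb C^{N'}$, $N'\geq 2$, be a real-analytic strictly pseudoconvex hypersurface. Then every $C^\infty$ CR map $f:E\to M'$ extends holomorphically to a neighbourhood of $0$.*

This proves the conjecture stated in [PS] in all dimensions. I do not claim that Theorem A contains the results of [CPS, D, MMZ1, MMZ2], whose hypotheses are of a different kind.

### Tools

Besides classical facts, such as the continuous edge-of-the-wedge theorem, we use three published results. None is needed for Theorem A.

- **(T)** If a smooth generic $E$ is minimal at $0$, every smooth CR map on $E$ is, near $0$, the boundary value of a map in $A^\infty(W)$ for some wedge $W$ (Tumanov; see [BER, Chapters 7–8]).
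- **(H)** A connected holomorphically nondegenerate real-analytic generic manifold is finitely nondegenerate on a dense set [BER, Theorem 11.5.1].
- **(LM)** A formal holomorphic map from a real-analytic generic manifold of finite type (equivalently, minimal) into a real-analytic strictly pseudoconvex hypersurface converges (Lamel–Mir [LM]).

The lift to a totally real manifold in Section 3 follows Webster [W] and Sukhov. The rescaling in Section 4 is modelled on Tougeron's implicit function theorem.

## 2. Totally real edges of class $C^1$

Let $S=\{s+i\phi(s):s\in\mathbb R^m\}$, where $\phi$ is $C^1$, $\phi(0)=0$ and $d\phi(0)=0$. After a cutoff, we may assume that $\phi$ has compact support and $\|d\phi\|\le\delta$, with $\delta\le 1/4$ as small as we wish. Put
$$Y(s,\theta)=s+i\phi(s)+i\theta .$$

For $v\in\mathbb R^m\setminus0$, a *$v$-wedge* is a set $\{Y(s,\theta):|s|,|\theta|<r,\ \theta\in\Gamma\}$, where $\Gamma\subset\mathbb R^m\setminus 0$ is an open convex cone containing $v$. Every wedge with edge $S$ contains a $v$-wedge for some $v$. Indeed, choose $\alpha+iv$ in its cone with $v\neq0$. With $\varepsilon=|\theta|/|v|$,
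$$Y(s,\theta)=Y(s-\varepsilon\alpha,0)+\varepsilon\alpha+i\theta+o(\varepsilon)\qquad\text{as }(s,\theta)\to0.$$

Let $\mathcal A(S,v)$ be the algebra of germs on $S$ that are continuous boundary values of functions holomorphic in a $v$-wedge. It is closed under composition with holomorphic functions. We use the same notation for vector-valued functions.

**Lemma 1** (Baouendi–Treves [BT]). *Each $h\in\mathcal A(S,v)$ is a uniform limit of entire functions on the closure of a smaller $v$-wedge. If $h=0$ on $S$ near $0$, its extension vanishes on a smaller $v$-wedge.*

*Proof.* We check that the usual proof works for $C^1$ edges. Take a cutoff $\chi$ with small support, equal to $1$ for $|s|\le2r_1$, and set
$$h_\lambda(y)=(\lambda/\pi)^{m/2}\int_S e^{-\lambda\sum(y_j-y_j')^2}\chi(\operatorname{Re}y')h(y')\,dy'.$$

Let $y=Y(s,\theta)$, with $|s|\le r_1$, $|\theta|\le r_1/4$ and $\theta$ in a closed subcone. If $y'=Y(s',t\theta)$, with $0\le t\le1$ and $s'\in\operatorname{supp}d\chi$, then $\operatorname{Re}\sum(y_j-y'_j)^2\ge 3r_1^2/4$. By Stokes' theorem we may therefore replace $S$ by $S+i\theta$ with an exponentially small error.

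On $S+i\theta$ the kernel has integral $1$, as one sees by deforming $\phi$ to $0$. It is bounded by $C\lambda^{m/2}e^{-\lambda|s-s'|^2/2}$. Hence $h_\lambda\to h$ uniformly as $\lambda\to\infty$, which gives both claims. ∎

**Proposition 2.** *If $\bar y\in\mathcal A(S,v)$, then $S$ is real-analytic near $0$. Moreover, every $h$ with $h,\bar h\in\mathcal A(S,v)$ is the restriction of a holomorphic germ.*

*Proof.* Let $\Psi\in\mathcal A(S,v)$ have boundary values $\operatorname{Im}y$, so that $\Psi(Y(s,0))=\phi(s)$. It suffices to show that $h(Y(s,0))$ is real-analytic in $s$ for every real-valued $h\in\mathcal A(S,v)$, since this applies to the components of $\Psi$.

Apply Lemma 1 to $h$ and $\Psi$, and let $K$ be the resulting closed wedge. The approximants converge uniformly on the polynomial hull $\widehat K$. Thus $h$ and $\Psi$ extend continuously to $\widehat K$. They are holomorphic in its interior and along analytic discs contained in it.

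*Step 1: Bishop discs.* Fix a smooth function $\psi\not\equiv 0$ from the unit circle to $[0,1]$ that vanishes on an arc $I$ around $1$. Let $T$ be the harmonic conjugation operator. For $c,b\in\mathbb R^m$, the equation
$$X=c-T(\phi\circ X+\psi b)$$
has a unique solution in $L^2$, by contraction.

The iterates starting at $c$ satisfy $\|X'\|_2\le C|b|$. Hence so does the solution, and $\|X-c\|_\infty\le C|b|$. The solution is Lipschitz in $(c,b)$ with values in $L^2$, and locally bounded in $W^{1,2}$. It is therefore continuous in $(c,b)$ for the sup norm.

The function $Y(X,\psi b)$ is the boundary value of a continuous analytic disc $\gamma=\gamma_{c,b}$ with $\operatorname{Re}\gamma(0)=c$. Let $\Omega$ be the open set of sufficiently small $(c,b)$ with $b$ in the open cone defining $K$. For these parameters the boundary of the disc lies in $K$, so the disc lies in $\widehat K$.

Both $\Psi\circ\gamma$ and $\gamma-i\Psi\circ\gamma$ are real on $I$. By Schwarz reflection, $\gamma$ and $\Psi\circ\gamma$ extend to a fixed neighbourhood of $1$, with uniform bounds and continuous dependence on $(c,b)$. In particular, the map
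$$J:\Omega\to\mathbb R^{2m},\qquad J(c,b)=(a,a'):=\Bigl(X(1),\ \tfrac{d}{dt}X(e^{it})\big|_{t=0}\Bigr)$$
is continuous.

*Step 2: $J$ is injective.* Suppose two discs have the same $(a,a')$. Then they agree to first order at $1$, so
$$B(\omega)=-\frac{\omega}{(\omega-1)^2}\,(\gamma_1-\gamma_2)(\omega)$$
is a continuous analytic disc with $B(0)=0$. On the circle, the factor in front equals $|\omega-1|^{-2}$. With $\psi_1=\psi|\omega-1|^{-2}$ and $b=b_1-b_2$, we obtain
$$|\operatorname{Im}B-\psi_1b|\le\delta|\operatorname{Re}B|.$$

Use normalized measure on the circle. Since $B(0)=0$, we have $\|\operatorname{Re}B\|_2=\|\operatorname{Im}B\|_2$, and hence $\|\operatorname{Re}B\|_2\le2\|\psi_1\|_2|b|$. Since $\operatorname{Im}B$ has mean zero,
$$\|\psi_1\|_1|b|\le2\delta\|\psi_1\|_2|b|.$$
If $\delta$ was chosen small in terms of $\psi$, this forces $b=0$. Then $B=0$ and $c_1=c_2$.

By invariance of domain, $J$ is a homeomorphism onto an open set. For a fixed small $b$ in the cone, the map $c\mapsto c-X(1)$ sends the ball $|c|\le C|b|$ into itself. Brouwer's theorem gives a disc with $a=0$. Since $J(\Omega)$ is open, it contains a neighbourhood of some point $(0,v^*)$ with $v^*\ne0$.

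*Step 3: the discs fill a wedge.* For $(a,a')$ near $(0,v^*)$, let $\gamma$ be the corresponding disc. For small $\varepsilon>0$ put $y=\gamma(e^{-\varepsilon})$. The uniform bounds of Step 1 give
$$y=Y(a,0)+i\varepsilon\bigl(a'+i\,d\phi(a)a'\bigr)+O(\varepsilon^2),\qquad \Psi(y)=\phi(a)+i\varepsilon\, d\phi(a)a'+O(\varepsilon^2).$$
Write $y=Y(s,\theta)$. As $(a,\varepsilon)\to0$, uniformly in $a'$,
$$s=a+O(\varepsilon),\qquad \theta=\varepsilon a'+o(\varepsilon),\qquad \Psi(y)=\phi(s)+o(\varepsilon).$$

Fix a small $r>0$. Let $|\beta-v^*|\le r$, and let $s_0$ and $\varepsilon$ be small. The continuous map
$$(a,a')\mapsto(a-s+s_0,\ a'-\theta/\varepsilon+\beta)$$
sends $\{|a-s_0|\le C\varepsilon,\ |a'-v^*|\le2r\}$ into itself. At a fixed point, $y=Y(s_0,\varepsilon\beta)$. Consequently $\widehat K$ contains a $v^*$-wedge, and on that wedge
$$\Psi(Y(s,\theta))=\phi(s)+o(|\theta|)\qquad\text{as }(s,\theta)\to0. \tag{2}$$

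*Step 4: straightening the edge.* Let $\sigma=s+i\theta$ be small, with $\theta$ in a narrower cone around $v^*$. For a fixed small $\kappa>0$, the ball with centre $Y(s,\theta)$ and radius $2\kappa|\theta|$ lies in the wedge of Step 3. By (2), $\Psi=\phi(s)+o(|\theta|)$ on this ball. By Cauchy's estimate, $d\Psi=o(1)$ on the closed ball of half the radius.

Thus $y\mapsto\sigma+i\Psi(y)$ is a contraction of the smaller ball into its interior. Its fixed point $y(\sigma)$ is holomorphic in $\sigma$, by uniqueness and the implicit function theorem. It satisfies $y(\sigma)=Y(s,0)+O(|\theta|)$.

So $h(y(\sigma))$ is holomorphic in a wedge with edge $\mathbb R^m$, and has the continuous real boundary values $h(Y(s,0))$. The edge-of-the-wedge theorem, applied to this function and to $\overline{h(y(\bar\sigma))}$, shows that these values are real-analytic. ∎

## 3. Reduction to a totally real edge, and Theorem A(a)

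The hypotheses of Theorem A are invariant under linear changes of $x$. Choose coordinates $x=(z,w)\in\mathbb C^n\times\mathbb C^d$ with $T_0E=\{\operatorname{Im}w=0\}$. Let $L_1,\dots,L_n$ be the continuous $(1,0)$ fields tangent to $E$ with $L_qz_j=\delta_{qj}$.

**Lemma 3.** *Let $f\in A^k(W)$, $k\geq1$, and $u\in\mathcal J_k$. Then, on $E$ near $0$,*
$$u(x,\bar F)=0,\qquad u_\zeta(x,\bar F)\cdot\overline{L_qF}=0\quad(1\le q\le n).$$

*Proof.* The first identity holds for $\mathcal J_0$. Suppose it holds for $\mathcal J_j$, with $j<k$. Apply $L_q$ and use $L_q\bar F=0$. The gradients $u_x(x,\bar F)$, $u\in\mathcal J_j$, then annihilate the $n$-dimensional space $T_x^{1,0}E$. Any $d+1$ of them are therefore dependent, which proves the identity for $\mathcal J_{j+1}$.

For the second identity, take $\nu$ in the cone of $W$ and put $u^\varepsilon(x)=u(x+\varepsilon\nu,\overline{F(x)})$. These functions are $C^1$ on $E$. As $\varepsilon\downarrow0$, locally uniformly,
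$$u^\varepsilon\to0,\qquad \bar L_qu^\varepsilon\to u_\zeta(x,\bar F)\cdot\overline{L_qF}.$$

Let $\omega_q=dx_1\wedge\dots\wedge dx_p\wedge\bigwedge_{j\ne q}d\bar z_j$. The top-degree form $d\bar z_q\wedge\omega_q$ vanishes nowhere on $E$ near $0$. For every test function $\chi$, Stokes' theorem gives
$$\int_E\chi\,(\bar L_qu^\varepsilon)\,d\bar z_q\wedge\omega_q=\int_E\chi\,du^\varepsilon\wedge\omega_q=-\int_Eu^\varepsilon\,d\chi\wedge\omega_q\longrightarrow0 .$$
Hence the limit of $\bar L_qu^\varepsilon$ is zero. ∎

Write $\zeta=(\xi,\eta)\in\mathbb C^n\times\mathbb C^{N-n}$ and $\bar F=(\bar z,g)$, where $g=(\bar w,\bar f)$. Let $u=(u_1,\dots,u_{N-n})$ define the Levi determinant in the hypothesis of Theorem A.

By Lemma 3, $u_{\xi_q}=-u_\eta\,\bar L_qg$ at the points $(x,\bar F)$. So that Levi determinant is a bounded multiple of
$$\Delta=\det u_\eta(x,\bar F).$$
Thus $\Delta(0)\ne0$ in case (a), and $\Delta$ is not flat in case (b).

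Put $m=p+n$ and $y=(x,\xi)\in\mathbb C^m$, and define
$$S=\{(x,\bar z):x\in E\},\qquad U(y,\eta)=u(x,\xi,\eta),\qquad G(y)=(w,f(x)).$$
The manifold $S$ is totally real of dimension $m$ and projects diffeomorphically onto $E$. The set $W\times\mathbb C^n$ is a wedge with edge $S$. On $S$ we have
$$U(y,g)=0,\qquad \det U_\eta(y,g)=\Delta,\qquad \bar g=G,\qquad \bar y=H(y,g), \tag{3}$$
where $H$ is holomorphic and $H(0,0)=0$. The last identity holds because $\bar y=(\xi,\bar w,z)$ on $S$.

The form of (3) is preserved by biholomorphic changes of $y$ fixing $0$. We may therefore assume that $S$ is as in Section 2, and that our wedge contains a $v$-wedge $\mathcal W$.

It suffices to prove that $S$ is real-analytic and that $G$ agrees with a holomorphic germ on a smaller wedge. Then $E$ is real-analytic. In the original coordinates that germ is independent of $\xi$, so it extends $f$.

**Proof of (a).** Since $\Delta(0)\ne0$, the implicit function theorem expresses $g$ on $S$ as a holomorphic function of $y$ and $j^kf$. Hence $g\in\mathcal A(S,v)$. By (3), $\bar g$ and $\bar y$ also belong to $\mathcal A(S,v)$. Proposition 2 and the uniqueness statement of Lemma 1 finish the proof. ∎

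## 4. Proof of Theorem A(b)

Every smooth function $h$ on $S$ has a unique Taylor series $\hat h\in\mathbb C[[y]]$, because $s\mapsto Y(s,0)$ is formally invertible over $\mathbb C$. Write $\hat h_j$ for its homogeneous part of degree $j$.

Let $\mu$ be the order of $\hat\Delta$. By (a), we may assume $\mu\ge1$. A quadratic change of $y$ makes $\phi=O(|s|^3)$. The vector $v$ can be varied in an open set, so we may assume $\hat\Delta_\mu(v)\ne0$. After a real linear change, $v=e_1$.

*Step 1: blowing up the origin.* Let $\pi(t,\tau)=(t,t\tau)$ for $(t,\tau)\in\mathbb C\times\mathbb C^{m-1}$. For real $(a,b)$, write $\phi(a,ab)=a^3\kappa(a,b)$, where $\kappa=(\kappa_1,\kappa')$ is smooth. The equations
$$t=a(1+ia^2\kappa_1),\qquad \tau=\frac{b+ia^2\kappa'}{1+ia^2\kappa_1}$$
parametrize a smooth manifold $\tilde S$ with $T_0\tilde S=\mathbb R^m$ and $\pi(\tilde S)\subset S$. The points with $t\ne0$ are dense in $\tilde S$.

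For $q\in\tilde S$ and real $\theta$,
$$\pi(q+i\theta)=\pi(q)+i\theta_1e_1+o(|\theta|)\qquad\text{as }(q,\theta)\to0.$$
So $\pi$ maps a small $e_1$-wedge of $\tilde S$ into $\mathcal W$. In particular $t\ne0$ on that wedge. Write $\tilde{\mathcal A}=\mathcal A(\tilde S,e_1)$.

We need a division rule. If $h\in A^\infty(\mathcal W)$ and $h=O(|y|^j)$ on $S$, then
$$t^{-j}\,h\circ\pi\in\tilde{\mathcal A},\quad\text{with value }\hat h_j(e_1)\text{ at }0. \tag{4}$$
Indeed, Taylor's formula along the curves $\lambda\mapsto Y(\lambda s,\lambda\theta)$ gives $h=\hat h_j+O(|y|^{j+1})$ on $\mathcal W\cup S$. The quotient is therefore $\hat h_j(1,\tau)+O(|t|)$, and is continuous also where $t=0$.

*Step 2: solving for $g$ on $\tilde S$.* Let $P$ be the Taylor polynomial of $g$ of degree $2\mu$. Put $B(y)=U_\eta(y,P(y))$, and let $B^\sharp$ be its adjugate matrix. Expand
$$U(y,P+\eta)=U(y,P)+B\eta+Q(y,\eta)[\eta,\eta].$$
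The bilinear map $Q$ depends holomorphically on $y$, $\eta$ and $j^kf$.

On $\tilde S$ write $g\circ\pi=P\circ\pi+t^\mu\tilde g$, where $\tilde g$ is continuous and $\tilde g(0)=0$. Substitute into (3), with $y=\pi(t,\tau)$, and multiply by $t^{-2\mu}B^\sharp$. This gives
$$\alpha+\beta\,\tilde g+B^\sharp Q(y,t^\mu\tilde g)[\tilde g,\tilde g]=0, \tag{5}$$
where $\alpha=t^{-2\mu}B^\sharp U(y,P)$ and $\beta=t^{-\mu}\det B$.

On $S$, both $U(y,P)$ and $\det B-\Delta$ are $O(|y|^{2\mu+1})$. By (4), $\alpha,\beta\in\tilde{\mathcal A}$, with
$$\alpha(0)=0,\qquad \beta(0)=\hat\Delta_\mu(e_1)\ne0.$$
By continuity, (5) holds also where $t=0$.

The left side of (5) is holomorphic in $\tilde g$ and in the parameters $\alpha,\beta,t,\tau,j^kf$. These parameters all belong to $\tilde{\mathcal A}$, and the derivative in $\tilde g$ at the origin is $\beta(0)\,\mathrm{Id}$. The implicit function theorem gives $\tilde g\in\tilde{\mathcal A}$.

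Since $P(0)=0$ and $\mu\ge1$, it follows that $t^{-1}g\circ\pi\in\tilde{\mathcal A}$. The last identity in (3) now gives, on $\tilde S$,
$$(\bar t,\ \bar t\bar\tau)=t\,(\sigma_1,\sigma')\qquad\text{with }\sigma_1,\sigma'\in\tilde{\mathcal A}.$$
Here $|\sigma_1|=1$ on $\tilde S$. So $\bar t=t\sigma_1$ and $\bar\tau=\sigma'/\sigma_1$ belong to $\tilde{\mathcal A}$. Proposition 2 applies to $\tilde S$. It shows that $g\circ\pi$ and its conjugate $G\circ\pi$ are restrictions to $\tilde S$ of holomorphic germs.

*Step 3: extension of $f$.* By Step 2, the series $\hat g\circ\pi$ and $\hat G\circ\pi$ converge. The substitution $\pi$ sends distinct monomials to distinct monomials and at most doubles their degrees. Hence the coefficients of $\hat g$ and $\hat G$ grow at most geometrically, and both series converge.

By Lemma 1, $G\circ\pi=\hat G\circ\pi$ on a small wedge of $\tilde S$. Its image under $\pi$ is open. By the identity theorem, $G=\hat G$ on $\mathcal W$ near $0$. Thus $f$ extends holomorphically, and so does $U$.

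*Step 4: analyticity of the edge.* We show that $g=\hat g$ on $S$ near $0$. Taking Taylor series in (3) gives $U(y,\hat g)\equiv0$, and shows that $D=\det U_\eta(y,\hat g)$ has Taylor series $\hat\Delta$.

Regard $D$ and $h=g-\hat g$ as smooth functions of $s\in\mathbb R^m$. Then $h$ is flat at $0$, and $\partial_{s_1}^\mu D\ne0$ on a small cube centred at $0$. From
$$0=U(y,g)-U(y,\hat g)=U_\eta(y,\hat g)h+O(|h|^2)$$
we obtain $|D||h|\le C|h|^2$. Therefore
$$h=0\quad\text{wherever }|D|>C|h|. \tag{6}$$

Let $\ell$ be a segment crossing the cube parallel to $e_1$. The set of points where $h|_\ell$ vanishes to infinite order is closed. It is also open. Indeed, $D|_\ell$ vanishes to order at most $\mu$ at such a point, so (6) applies in a punctured neighbourhood of it in $\ell$. Hence $h|_\ell\equiv0$ as soon as $h$ vanishes on a subinterval of $\ell$.

For small $\varepsilon>0$, the inequality $|D|>C|h|$ holds at $\varepsilon e_1$, and hence near that point. So $h=0$ on a neighbourhood of $\varepsilon e_1$. The segments meeting this neighbourhood cover a neighbourhood of $0$. Thus $g=\hat g$ near $0$.

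By (3), $\bar y\in\mathcal A(S,e_1)$. Proposition 2 shows that $S$ is real-analytic. ∎

## 5. Proofs of the corollaries

We use the coordinates $(z,w)$ and the fields $L_q$ of Section 3.

**Corollary 1.** Assume (1). Put $R_i=r_i(F(x),\zeta)$ and $u_j=\rho_j(F(x),\zeta)$. The forms $d(r_i\circ F)(0)$ are independent and vanish on $T_0E$. So $R_z(0)=0$ and $R_w(0)$ is invertible. Also $\partial_xu_j(0)=0$. The functions
$$u_{jq}=\det\frac{\partial(u_j,R)}{\partial(z_q,w)}\in\mathcal J_1$$
therefore satisfy $\partial_\zeta u_{jq}(0)=\det R_w(0)\,\partial_\zeta\partial_{z_q}u_j(0)$.

Up to a nonzero factor, this covector sends $\bar Z$ to the Levi form of $\rho_j$ evaluated at $(F_{z_q}(0),Z)$. The vectors $F_{z_q}(0)$ span $V$. Hence the common kernel of the $\zeta$-gradients of $R_i,u_j,u_{jq}$ at $0$ consists of those $\bar Z$ for which $Z\in T_0^cM$ is orthogonal to $\sum\mathcal L_jV$.

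By (1), this kernel has dimension at most $n$. So some Levi determinant of order $1$ is nonzero at $0$, and Theorem A(a) applies. ∎

**Corollary 2.** The hypothesis does not depend on the basis $L_q$, since the module over smooth functions spanned by the rows does not. Take $M=E\times M'$ and $\zeta=(\zeta',\zeta'')\in\mathbb C^p\times\mathbb C^{N'}$. Write $E=\{w=\Theta(z,\bar x)\}$, where $\Theta_{\bar w}(0)=\mathrm{Id}$, and put $R=w-\Theta(z,\zeta')$.

The operator
$$T_qu:=\det\frac{\partial(u,R)}{\partial(z_q,w)}=u_{z_q}+u_w\Theta_{z_q}$$
maps $\mathcal J_j$ into $\mathcal J_{j+1}$. It commutes with $\partial_{\zeta''}$ and satisfies $(T_qu)(x,\bar F)=L_q[u(x,\bar F)]$.

Form the Levi determinant of $R$ and the relevant $N'$ functions $T^\alpha\rho'_j(f(x),\zeta'')$, with respect to the last $d+N'$ variables $\zeta$. Since $R$ is independent of $\zeta''$, the matrix is block triangular. Its determinant is a nonvanishing function times the given determinant, so Theorem A(b) applies. ∎

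**Corollary 3.** Let $\mathbb K$ be the fraction field of the ring of Taylor series at $0$ of smooth functions on $E$. Let $\mathcal V\subset\mathbb K^p$ be the span of the rows in Corollary 2. It is stable under the $L_q$. We must show that $\mathcal V=\mathbb K^p$.

Let $L'_1,\dots,L'_n$ be an analytic basis of the $(1,0)$ fields on $M'$. Since $f$ is CR,
$$L_q(h\circ f)=\sum_jc_{qj}\,(L'_jh)\circ f$$
for smooth functions $h$ on $M'$. The matrix $f'$ is invertible over $\mathbb K$, and hence so is $(c_{qj})$. By induction, $\mathcal V$ contains all the vectors $(L'^\alpha\partial_{\bar Z'}\rho'_j)\circ f$.

By (H), some determinant $D'$ with rows $L'^\alpha\partial_{\bar Z'}\rho_j'$ is a nonzero analytic germ on $M'$. The real Jacobian of $f:E\to M'$ is not flat, because the least singular value of $f'$ is at least $c|\det f'|$. A formal map with nonzero Jacobian pulls nonzero series back to nonzero series. So $D'\circ f\ne0$ in $\mathbb K$, and $\mathcal V=\mathbb K^p$.

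The last assertion follows from (T), since a CR diffeomorphism of generic manifolds has $\det f'(0)\neq0$. ∎

## 6. Proof of Theorem B

We combine (LM) with the local Hopf lemma of Baouendi–Rothschild [BR]; see also Huang–Krantz [HK]. We recall its proof.

**Lemma 4.** *Let $\varphi$ be harmonic in an upper half-disc centred at $0$, continuous up to the diameter, and flat at $0$. If $\varphi\ge0$ on the diameter, then $\varphi=0$ on the diameter near $0$.*

*Proof.* Subtract from $\varphi$ the Poisson integral of its values on a small interval $[-r,r]$. The difference vanishes on $(-r,r)$ and extends harmonically by reflection. Since $\varphi$ is flat, the asymptotic expansion
$$\int_{-r}^r\frac{\varphi(s)\,ds}{s^2+\sigma^2}\sim\sum_{j\ge0}(-1)^j\sigma^{2j}\int_{-r}^r\frac{\varphi(s)}{s^{2j+2}}\,ds\qquad(\sigma\downarrow0)$$
is a convergent series. So the integrals on the right are at most $C^{2j+2}$. As $\varphi\ge0$ on $[-r,r]$, it vanishes for $|s|<\min(r,1/C)$. ∎

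Let $f$ be as in Theorem B. By (T), $f\in A^\infty(W)$ for some wedge $W$. Its Taylor series $\hat f$ is a formal holomorphic map sending $E$ into $M'$. By (LM) it converges, so $\hat f(E)\subset M'$ near $0$. The difference $h=f-\hat f$ is flat. We must show that it vanishes.

Choose holomorphic coordinates in which $M'$ has a real-analytic defining function $\rho'$ with positive definite real Hessian. On $E$ we have $\rho'(f,\bar f)=\rho'(\hat f,\overline{\hat f})=0$. Convexity therefore gives
$$-\operatorname{Re}\bigl[\rho'_{Z'}(\hat f,\overline{\hat f})\cdot h\bigr]\ge c|h|^2\quad\text{on }E\text{ near }0, \tag{7}$$
with $c>0$.

Let $\Lambda:(\mathbb R^m,0)\to(E,0)$ be an analytic parametrization. Since $E$ is generic, its complexification is a submersion onto $\mathbb C^p$. So $\Lambda^{-1}(W)$ is a wedge with edge $\mathbb R^m$. It contains all small $s+i\theta$ with $\theta$ in some open convex cone $\Gamma$.

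For unit vectors $v\in\Gamma$, the curves $x(t)=\Lambda(tv)$ map a fixed upper half-disc into $W$, and its diameter into $E$. The function
$$\varphi(t)=-\operatorname{Re}\Bigl[\rho'_{Z'}\bigl(\hat f(x(t)),\overline{\hat f(x(\bar t))}\bigr)\cdot h(x(t))\Bigr]$$
is harmonic in the half-disc, continuous up to the diameter, and flat at $0$. By (7), $\varphi(t)\ge c|h(x(t))|^2$ for real $t$.

Lemma 4 gives $h(x(t))=0$ for small real $t$. By uniqueness in one variable, this holds on the whole half-disc and its diameter. Varying $v$, we find that $h\circ\Lambda$ vanishes on an open truncated cone in $\mathbb R^m$.

Apply Lemma 1 at a point of this cone, and then the identity theorem. It follows that $h\circ\Lambda$ vanishes on the wedge, and hence on $\mathbb R^m$ near $0$. So $f=\hat f$. ∎

## 7. Sharpness

**No finite smoothness suffices in Theorem A(b).** Let $W=\{\operatorname{Im}w>|z|^2\}\subset\mathbb C^2$, $E=\partial W$, and $f=z^{2k+3}/w$. Since $|w|\ge|z|^2$ on $W$, we have $f\in A^k(W)$, but $f$ does not extend. The set $F(E)$ lies in
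$$M=\{\operatorname{Im}w=|z|^2,\ wZ_3=z^{2k+3}\}.$$
The functions $w-\zeta_2-2iz\zeta_1$ and $\zeta_2\zeta_3-\zeta_1^{2k+3}$ give the Levi determinant $-\bar w$, which vanishes only to first order.

**Flat determinants do not suffice, even with an isolated zero.** Let $E=\mathbb R$ and let $W$ be the upper half-plane. Put
$$P_\pm(x)=\cosh\sqrt{\pm i/x},\qquad f=(f_1,f_2)=(1/P_+,\ P_-/P_+^2).$$
For small $x$ in a sector slightly larger than $W$,
$$|P_+|\ge e^{0.6|x|^{-1/2}},\qquad |P_-|\le e^{|x|^{-1/2}}.$$
By Cauchy's estimates, $f\in A^\infty(W)$ and $f$ is flat. Since $f\not\equiv0$, it does not extend.

On $\mathbb R$ we have $f_2\bar f_1=f_1^2$. So $F(E)$ lies in $M=\{Z_1=\bar Z_1,\ Z_3\bar Z_2=Z_2^2\}$. The functions $x-\zeta_1$, $f_2\zeta_2-f_1^2$ and $f_1\zeta_3-\zeta_2^2$ give the Levi determinant $-f_1f_2$, which is nonzero on $\mathbb R\setminus0$.

**The wedge is needed in Corollary 3.** Kossovskiy and Lamel [KL] constructed holomorphically nondegenerate real-analytic hypersurfaces that are smoothly CR equivalent but not biholomorphically equivalent.
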